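\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\e{\epsilon}
\def\p{\partial}
\def\wt{\widetilde}
\def\ov{\overline}
\def\sm{\setminus}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cH{{\mathcal H}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Singular Stein fillings of the standard contact sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
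\maketitle

\begin{abstract}
Fang, Huang, Yin and Zhou conjectured that a normal Stein space with isolated singularities is smooth if its boundary is the standard contact sphere. We prove this in complex dimensions three and four, with no assumption on the singularities. In every dimension $n$ we prove it when the odd Betti numbers of the space vanish, and also when the links are rational homology spheres. These results come from a general theorem: a singular point of such a space is Gorenstein and terminal, its minimal log discrepancy exceeds $n/2$, and it lies on an analytic cycle of positive codimension that is nonzero in the rational cohomology of its link. For $n\ge5$ we do not exclude all points of this last kind. The proof attaches pseudoholomorphic lines to small analytic discs through the singular point.
\end{abstract}

\section{Introduction}

Let $W$ be a normal Stein space of dimension $n$ with finitely many singular points and a compact smooth strongly pseudoconvex boundary. The complex tangencies form a contact structure on $\p W$, and likewise on the link $L$ of each singular point. The boundary of the unit ball in $\CC^n$ is the standard contact sphere $(S^{2n-1},\xi_{std})$. Whether the smoothness of $W$ can be read from $\p W$ is the regularity question in the complex Plateau problem of Harvey--Lawson \cite{HL}. For a single surface singularity, Mumford \cite{Mum} showed that the topology of the link decides it. Brieskorn spheres show that this fails when $n\ge3$, and one turns to the contact structure.

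By the theorem of Gromov \cite{Gr} and Eliashberg--Floer--McDuff \cite{McD}, a smooth $W$ bounded by $(S^{2n-1},\xi_{std})$ is diffeomorphic to a ball. Fang--Huang--Yin--Zhou needed a singular version of this theorem to construct Levi-flat hypersurfaces with prescribed boundary, and proposed the following \cite[Conjecture 4.9]{FHYZ}.

\begin{conjecture}\label{conj}
If $n\ge3$ and $\p W$ is contactomorphic to $(S^{2n-1},\xi_{std})$, then $W$ is smooth and diffeomorphic to the ball.
\end{conjecture}

They proved it for complete intersection singularities by inserting Milnor fibers. Gironella--Zhou \cite{GZ} proved it for quotient singularities by orbifold Floer theory. When $W$ is a small neighborhood of one point, the statement is a conjecture of Seidel. In that local case McLean \cite{McL} computed the minimal log discrepancy from the Reeb dynamics of the link. This settled $n=3$ and reduced the other dimensions to Shokurov's conjecture that the minimal log discrepancy equals $n$ only at smooth points. The upper bound $n$ was obtained for isolated Fano cones by Li--Zhou \cite{LZ} and in general by Landi \cite{La}; neither paper settles the case of equality.

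For a general $W$, an unknown Stein cobordism separates the links from the boundary, and McLean's computation does not apply. As observed in \cite{FHYZ}, it was unclear whether even Shokurov's conjecture would help. To our knowledge, Conjecture \ref{conj} was open for arbitrary singularities in every dimension $n\ge3$. Our main result is the following.

\begin{theorem}\label{main}
Let $W$ be a normal Stein space of dimension $n\ge3$ with finitely many singular points, whose compact smooth strongly pseudoconvex boundary is contactomorphic to $(S^{2n-1},\xi_{std})$. Assume {\bf one} of the following:
\begin{enumerate}[label=({\bf\Alph*})]
\item $n\le4$;
\item $H^k(W;\QQ)=0$ for every odd $k$ with $3\le k\le n$;
\item the link $L$ of each singular point has $H^k(L;\QQ)=0$ for every even $k$ with $0<k<n$.
\end{enumerate}
Then $W$ is a Stein manifold diffeomorphic to the ball.
\end{theorem}

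Condition {\bf(B)} is also necessary for the conclusion. It holds for every contractible $W$, in particular in the local case. Condition {\bf(C)} holds for complete intersections, for quotient singularities and for all rational homology manifolds.

A compact strongly pseudoconvex CR manifold of dimension at least five bounds a normal Stein space with isolated singularities \cite{BdM,HL}. Thus {\bf(A)} gives a statement about abstract CR structures.

\begin{corollary}
Every smooth strongly pseudoconvex CR structure on $(S^5,\xi_{std})$ or $(S^7,\xi_{std})$ is the boundary of a Stein manifold diffeomorphic to the ball.
\end{corollary}

Theorem \ref{main} follows from a result that holds in all dimensions and uses the complex structure only near the singular points.

\begin{theorem}\label{structure}
Let $(V_1,p_1),\dots,(V_\ell,p_\ell)$, $\ell\ge1$, be normal isolated singularities of dimension $n\ge2$, none of them smooth, with links $L_i$. Suppose there is a connected Liouville cobordism $C$ with $c_1(C)=0$ from $L_1\sqcup\dots\sqcup L_\ell$ to $(S^{2n-1},\xi_{std})$. Then $n\ge5$, and for each $i$ the following hold:
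\begin{enumerate}[label=({\bf\Roman*})]
\item $p_i$ is Gorenstein and terminal;
\item its minimal log discrepancy is $n-m$ for an integer $m$ with $1\le m<n/2$;
\item there is an analytic cycle of pure codimension $m$ in $(V_i,p_i)$ whose class in $H^{2m}(L_i;\ZZ)$ is sent to $1$ by some homomorphism to $\ZZ$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove Conjecture \ref{conj} in full for $n\ge5$, and {\bf(I)--(III)} alone cannot do so. They hold, with $n=7$ and $m=2$, for the cone over $Gr(2,5)$. That cone is excluded from $W$ for a different reason: its link has $c_2\ne0$, whereas $H^4$ of the cobordism vanishes (see \S5). We do not know how to use the higher Chern classes at an arbitrary singular point.
\end{remark}

The proof has three parts. In \S2 we study holomorphic discs near a singular point $p$, using an analytic form of the finite-dimensional model of Grinberg--Kazhdan \cite{GK} and Drinfeld \cite{Dr}. We call a disc through $p$ \emph{stable of type $E$} if it and all nearby discs through $p$ lift to discs that cross the same exceptional divisor $E$ of a resolution. Such discs play the role of the general members of Nash's families of arcs; compare \cite{KN}. Deforming a stable disc away from $p$ sweeps out an analytic cycle $G$, possibly zero, whose dimension is the log discrepancy $a$ of $E$.

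In \S3 we cap off $C$ with a hyperplane and study pseudoholomorphic lines, as in \cite{McD}. The local model shows that curves degenerate onto the singular points only in real codimension two, however bad these points are. In \S4 we prove the key statement:

\begin{theorem}\label{key}
In the situation of Theorem \ref{structure}, let $G$ be the cycle of a sufficiently small stable disc, and let $\zeta\in H_{2a-1}(L_i;\ZZ)$ be the class of the link of $G$. Some homomorphism $H_{2a-1}(C;\ZZ)\to\ZZ$ takes the value $1$ on the image of $\zeta$.
\end{theorem}

The proof is modeled on the argument in Floer theory by which the vanishing of the unit annihilates every module; see \cite{Se,Zh}. No Floer theory on a singular space is needed, however. The following example shows the one-parameter family that we use.

\begin{example}
Take the smooth point $0\in\CC^n$ and the disc $t\mapsto tv$. Consider the maps $u(t)=f+tv+\e v'/t$ on the unit disc, where $v,v'\neq 0$ are fixed, $\e>0$ is very small and $|f|\le\rho$. For small $z>0$, the condition $u(z)=0$ gives $f=-zv-\e v'/z$. Let $z$ decrease from a small fixed value $z_0$ until $|f|$ reaches $\rho$. At the start, $u$ is close to a disc through $0$ with a line attached elsewhere. At the end, $u$ is close to a line through $0$ attached to a disc that misses $0$. In general, the number of curves at the first end is $\pm1$, and the number at the second end is an intersection number with the link of $G$.
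\end{example}

In \S5 we deduce Theorems \ref{structure} and \ref{main}.

\section{Local theory: Discs through an isolated singularity}

In this section $(V,p)$ is a normal isolated singularity of dimension $n\ge2$ that is not smooth. We take for $V$ the part of a representative in $\CC^N$ lying in a small closed ball of radius $R$ about $p=0$. Put $L=\p V$ and $V^*=V\sm\{p\}$.

Fix a resolution $\mu:\wt V\to V$ that is the blow-up of an ideal $(b_0,\dots,b_l)$ with zero set $\{p\}$, and whose exceptional divisor has simple normal crossings. Let $E_j$ be its components, and let $\sum\nu_jE_j$ be the divisor of the ideal.

We assume given a continuous nowhere vanishing section $\Omega$ of the canonical bundle of $V^*$. Let $k_j\in\ZZ$ be its winding number about $E_j$ with respect to a local frame of $K_{\wt V}$, and put $a(E_j)=k_j+1$. Then
\begin{equation}\label{canonical}
c_1(K_{\wt V})=\sum k_j[E_j]\quad\hbox{in }H^2(\wt V;\ZZ).
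\end{equation}

Let $D=\{|t|\le1\}$. A \emph{disc} is a holomorphic map $u$ of class $W^{1,4}$ from $D$ to the interior of $V$ with $p\notin u(\p D)$. Its lift to $\wt V$ is denoted by $\wt u$. A point of $u^{-1}(p)$ is a \emph{passage}. It has \emph{type} $E_j$ if $\wt u$ is transversal to $E_j$ there and meets no other component there. We put
$$\nu(u)=\sum\nu_j\,(E_j\cdot\wt u).$$
This is the number of common zeros of the $b_i\circ u$, counted with multiplicity. It is upper semicontinuous, by Rouch\'e's theorem applied to a general linear combination of the $b_i$ near each passage.

\subsection{A finite-dimensional model}

Fix a disc $u_0$. Choose linear coordinates $(x,y)\in\CC^n\times\CC^{N-n}$ and functions $h=(h_1,\dots,h_{N-n})$ vanishing on $V$ such that $\delta=\det h_y$ is not identically zero along $u_0$. After shrinking the domain slightly, we may assume that $\delta\circ u_0\ne0$ on $\p D$. Where $\delta\neq0$, the equations $h=0$ define $V$ and the projection $\pi(x,y)=x$ is a local biholomorphism. In particular $\delta(p)=0$.

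Let $\cH$ be the Banach space of holomorphic maps $D\to\CC^n$ of class $W^{1,4}$, and put $x_0=\pi\circ u_0$. For $x\in\cH$ near $x_0$, the loop $x|_{\p D}$ has a unique lift $\Lambda x$ to $V$ near $u_0|_{\p D}$. The Cauchy integral $u_x:D\to\CC^N$ of $\Lambda x$ depends holomorphically on $x$. We identify the discs near $u_0$ with the points of
$$\cD=\{x\hbox{ near }x_0:\ u_x|_{\p D}=\Lambda x\}.$$
Let $Q_x$ be the monic polynomial with the same zeros in $D$ as $\delta\circ u_x$. Fix $r\ge\nu(u_0)+3$, and divide:
$$x=\bar x+Q_x^r\,\xi,\qquad \deg\bar x<r\deg Q_x,\quad \xi\in\cH.$$

\begin{lemma}\label{model}
The map $x\mapsto((Q_x,\bar x),\xi)$ identifies a neighborhood of $x_0$ in $\cD$ with $Y\times B$, where $Y$ is a finite-dimensional analytic set and $B$ is a ball in $\cH$. The class of $u_x$ modulo $Q_x^{r-1}$ is a holomorphic function of the point of $Y$ alone. The germ of $Y$ and this function are unchanged if $D$ is replaced by a union of smaller discs containing the zeros of $\delta\circ u_0$.
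\end{lemma}

\begin{proof}
Let $x\in\cD$, $u_x=(x,y)$ and $Q=Q_x$. Let $x'=x+Q^r\xi'$ with $\xi'$ small. We look for a lift $(x',y+Q^{r-1}v)$. Expand $h$ at $u_x$, multiply by the adjugate matrix $h_y^*$ and divide by $Q^r$. The equation $h=0$ becomes
$$\frac{\delta\circ u_x}{Q}\,v+h_y^*h_x\,\xi'+Q^{r-2}S(\xi',v)=0,$$
where $S$ is holomorphic and vanishes to second order. The coefficient of $v$ is invertible. The implicit function theorem therefore gives a small solution $v$, uniformly for $x$ near $x_0$. The resulting map has boundary loop $\Lambda x'$. Hence $x'\in\cD$, $u_{x'}\equiv u_x$ modulo $Q^{r-1}$, and $Q_{x'}=Q$.

Let $\xi_0$ be the quotient belonging to $x_0$. We may thus take for $Y$ the set of pairs $(Q,\bar x)$ such that $x=\bar x+Q^r\xi_0$ lies in $\cD$ and $Q_x=Q$. It is defined by holomorphic equations in a finite-dimensional space.

For the last assertion, the same argument applies on the smaller discs. Outside them $\pi$ is a local biholomorphism along $u_0$, so a map near $x_0$ lifts over $D$ if and only if it lifts over the smaller discs.
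\end{proof}

Consider the following subsets of $\cD$:
\begin{gather*}
\cD^\circ=\{\nu=0\},\qquad \cD_p=\{u(0)=p\},\\
\cD_E=\{\hbox{the only passage is }t=0,\hbox{ and it has type }E\}.
\end{gather*}
All passages are roots of $Q_x$. The number $\nu(u)$ is the colength of the ideal generated by the $b_i\circ u$ in $\CC[t]/(Q_x^{r-1})$. The value of $\wt u$ at a passage is given by the leading coefficients of the $b_i\circ u$ there. Consequently $\{\nu\ge c\}$ and $\cD_p$ have the form $Y'\times B$ with $Y'$ closed analytic. The sets $\cD^\circ$ and $\cD_E$ have this form with $Y'$ a Boolean combination of closed analytic sets.

If $Y'$ is a complex manifold, then $Y'\times B$ is a submanifold of the space of pairs $(Q,x)$ that lies in the graph of $x\mapsto Q_x$. It is therefore a complex submanifold of $\cH$, whose codimension is a constant minus $\dim Y'$. So we may speak of strata, irreducible components and codimensions of these sets, just as in finite dimensions.

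Let $\kappa$ be the winding number of $\pi^*(dx_1\wedge\dots\wedge dx_n)/\Omega$ along $u_0|_{\p D}$.

\begin{lemma}\label{codim}
\begin{enumerate}[label=(\roman*)]
\item Near $u\in\cD$, the set $\{\nu=\nu(u)\}$ is a submanifold of $\cH$ of codimension $\kappa+\sum k_j(E_j\cdot\wt u)$. Lifting identifies it with the manifold of discs in $\wt V$ near $\wt u$.
\item The sets $\cD^\circ$ and $\cD_E$, if nonempty, are submanifolds of codimensions $\kappa$ and $\kappa+a(E)$. For either of them, the complement of the set in its closure is locally a finite union of complex submanifolds of strictly larger codimension.
\item Suppose that, on a neighborhood of its passages, $u\in\cD$ is a uniform limit of holomorphic maps to $V^*$. Then $u\in\ov{\cD^\circ}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The discs in $\wt V$ near $\wt u$ form a complex Banach manifold \cite{Fo}. Composition with $\pi\circ\mu$ maps it to $\cH$. The differential is multiplication by the matrix $d(\pi\circ\mu)$ along $\wt u$. It is injective, and its cokernel has dimension equal to the number of zeros of the determinant. That number is $\kappa+\sum k_j(E_j\cdot\wt u)$. The image consists of discs with $\nu=\nu(u)$. Conversely, if $u'\to u$ and $\nu(u')=\nu(u)$, the monic greatest common divisors of the $b_i\circ u'$ converge to that of the $b_i\circ u$, so the lifts converge. This proves (i).

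Part (ii) follows from (i) and the description above, since $\wt u(0)\in E$ is one further transversal condition.

For (iii), apply Lemma \ref{model} with $u_0=u$ on small discs about the zeros of $\delta\circ u$. Use the given approximations about the passages, and $u$ itself about the other zeros. We get points of $Y$ that tend to the base point and have $\nu=0$.
\end{proof}

\subsection{Stable discs}

\begin{definition}
A disc $\gamma\in\cD_E$ is \emph{stable of type $E$} if $\cD_p=\cD_E$ near $\gamma$.
\end{definition}

\begin{lemma}\label{dichotomy}
Let $u_0\in\cD_{E_i}$. Either there are stable discs of type $E_i$ arbitrarily close to $u_0$, or there are integers $l_j\ge0$, not all zero, such that
$$\sum l_j\nu_j<\nu_i,\qquad \sum l_jk_j<k_i.$$
\end{lemma}

\begin{proof}
Near $u_0$ we have $\cD_{E_i}=\cD_p\cap\{\nu\ge\nu_i\}$, and this set is smooth. Let $S$ be an irreducible component of $\cD_p$ containing it. If $S=\cD_{E_i}$, the points of $S$ lying on no other component are stable.

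Otherwise $S$ has codimension less than $\kappa+k_i+1$. Choose $u\in S$ on no other component and with $\nu|_S$ minimal at $u$. Put $l_j=E_j\cdot\wt u$. Then $0<\sum l_j\nu_j<\nu_i$. Near $u$, the set $S$ is the hypersurface of $\{\nu=\nu(u)\}$ on which the lift sends $0$ into $\bigcup E_j$. By Lemma \ref{codim}, its codimension is $\kappa+\sum l_jk_j+1$.
\end{proof}

\subsection{The cycle of a stable disc}\label{slice}

Let $\gamma$ be stable of type $E$. Put $a=a(E)$, and from now on let $x_0=\pi\circ\gamma$. Choose a subspace $F\subset\cH$ of dimension $\kappa+a$ complementary to the tangent space of $\cD_E$ at $x_0$, with a Hermitian norm. Varying $F$ moves each point of $x_0+F$ other than $x_0$ in an arbitrary direction. By parametric transversality, we may thus assume that away from $x_0$ the space $x_0+F$ is transversal to $\cD^\circ$ and to the strata of $\ov{\cD^\circ}\sm\cD^\circ$.

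When $x_0+f\in\cD$, write $u_f$ for the corresponding disc, and put $e(f)=u_f(0)$. For small $\rho>0$, consider the following subsets of $\{f\in F:|f|\le\rho\}$:
$$\cC^\circ=\{x_0+f\in\cD^\circ\},\qquad \cC=\ov{\cC^\circ},\qquad \cC'=\{x_0+f\in\ov{\cD^\circ}\}.$$
Choosing first $\rho$ and then $z_0>0$ small enough, we obtain the following properties.
\begin{enumerate}[label=(S\arabic*)]
\item $\cC$ is either empty or an analytic set of pure dimension $a\ge1$ through $0$. The set $\cC'\sm(\cC^\circ\cup\{0\})$ is a union of strata of dimension less than $a$. The sphere $|f|=\rho$ is transversal to all the strata, and $\p\cC^\circ=\cC^\circ\cap\{|f|=\rho\}$ is a pseudocycle representing the link of $\cC$.
\item If $0<|f|\le\rho$ and $x_0+f\in\cD$, then $e(f)\ne p$. If moreover $|f|=\rho$, then $u_f$ has no passage in $\{|t|\le z_0\}$.
\item There is exactly one $f_*$ with $|f_*|\le\rho$ such that $\nu(u_{f_*})\ge\nu(\gamma)$ and $u_{f_*}(z_0)=p$. It satisfies $|f_*|<\rho$ and is cut out transversally. The only passage of $u_{f_*}$ is $z_0$, and it has type $E$. We put $x_*=e(f_*)\in V^*$.
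\end{enumerate}
Here (S1) follows from Lemma \ref{codim}. The first part of (S2) is where stability is used, and the second part follows by compactness. For (S3), the position of the passage is a submersion on the manifold $\{\nu=\nu(\gamma)\}$ with zero fiber $\cD_E$. Hence $x_0+F$ meets this manifold in a smooth curve parametrized by that position.

By (S2), the map $e:(\cC,0)\to(V,p)$ is finite. We define the cycle of $\gamma$ and its link class by
$$G=e_*[\cC],\qquad \zeta=e_*[\p\cC^\circ]\in H_{2a-1}(V^*;\ZZ)=H_{2a-1}(L;\ZZ).$$
Both are zero when $\cC$ is empty. This is necessarily so unless $1\le a\le n$.

\begin{lemma}\label{degreeone}
If $a=n$, then $\zeta=d\,[L]$ for an integer $d\ge0$ with $d\ne1$.
\end{lemma}

\begin{proof}
The integer $d$ is the degree of $e$. Suppose $d=1$. Since $V$ is normal, $e$ is an isomorphism of germs. Put $\Phi_t(x)=u_{e^{-1}(x)}(t)$. This is a holomorphic family of germs $(V,p)\to(V,\gamma(t))$, and $\Phi_0$ is the identity. For small $t$ the differential of $\Phi_t$ is therefore injective on the Zariski tangent space at $p$. For $t\neq0$ its image lies in the $n$-dimensional space $T_{\gamma(t)}V$. So $p$ is smooth, a contradiction.
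\end{proof}

\section{Global theory: Lines in the capped cobordism}

We now work in the situation of Theorem \ref{structure}.

\subsection{The cap and the curves}

Rescale the Liouville forms and insert pieces of symplectizations as in \cite[Lemma 4.3]{FHYZ}. We may then glue the $V_i$, the cobordism $C$ and the complement of a ball in $\CC\PP^n$ to form a compact space $X$. It carries a symplectic form $\omega$ away from the $p_i$, which on each $V_i$ is a multiple of the Euclidean form. Let $H\subset X$ be the hyperplane at infinity. The form $\omega$ has a primitive $\lambda$ on $X\sm H$. We normalize it so that
\begin{equation}\label{area}
\int u^*\omega=u\cdot H+\int_{\p}u^*\lambda
\end{equation}
for every compact surface $u$ whose boundary misses $H$.

The manifold $X^\circ=X\sm(H\cup\{p_1,\dots,p_\ell\})$ is connected and retracts onto $C$. Choose a trivialization $\Omega$ of its canonical bundle, and use it in \S2 for every $V_i$. On the resolution $\mu:\wt X\to X$ we then have
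\begin{equation}\label{chern}
c_1(\wt X)=(n+1)[H]-\sum k_j[E_j],
\end{equation}
where the sum runs over the exceptional divisors of all the $p_i$.

Fix a small closed neighborhood $U$ of $H$. We use $\omega$-tame almost complex structures $J$ that agree with the given complex structures on $U$ and on all the $V_i$. A $J$-holomorphic curve in $X$ is understood to be holomorphic in the usual sense inside the $V_i$. A \emph{passage} now means a point mapped to any of the $p_i$.

Let $(V,p)$ be one of the $(V_i,p_i)$. By Lelong's inequality there is $\hbar>0$, independent of $J$, with the following property: a $J$-holomorphic disc of area less than $\hbar$, whose boundary lies in the part of $V$ within distance $R/3$ of $p$, is contained in the interior of $V$. A stable disc is \emph{small} if it lies in that part of $V$ and has area less than $\hbar$. Fix a small stable disc $\gamma$ of type $E$, together with the data of \S\ref{slice}.

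Choose an annulus $A=\{\tau\le|t|\le1\}$ on which $\delta\circ\gamma\ne0$. The lift $\Lambda$ is then defined for maps $A\to\CC^n$ uniformly close to $x_0$. Fix also a point $q\in H$ and a holomorphic defining function $w$ of $H$ near $q$.

\begin{definition}
A \emph{line} is a $J$-holomorphic map $\ell:\CC\cup\{\infty\}\to X$ with
$$\ell\cdot H=1,\qquad \ell(\infty)=q,\qquad w(\ell(s))=s^{-1}+O(s^{-2}).$$
A \emph{polar disc} of residue $\e>0$ is a $J$-holomorphic map $u:D\to X$ with
$$u\cdot H=1,\qquad u(0)=q,\qquad w(u(t))=t/\e+O(t^2),\qquad u|_A=\Lambda(x_0+f+g).$$
Here $f\in F$ and $|f|\le\rho$, while $g$ is holomorphic on $\{|t|\ge\tau\}$ with $g(\infty)=0$ and $\sup|g|\le\eta$.
\end{definition}

We take $\rho$ and $\eta>0$ so small that the last condition makes sense, and that the boundary loop of a polar disc stays within $R/3$ of $p$ and has $\int\lambda<\hbar$. We also take $z_0<\tau$. By positivity of intersections, a line or a polar disc meets $H$ at only one point.

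\begin{lemma}\label{compact}
\begin{enumerate}[label=(\roman*)]
\item The lines with $\ell(0)$ in a given compact subset of $X\sm H$ form a compact set.
\item Let $u_k$ be polar discs with residues $\e_k\to0$. After passing to a subsequence, $g_k\to0$ and $f_k\to f$ with $x_0+f\in\cD$. Moreover there is a line $\ell$ with $\ell(0)=e(f)$ such that
$$u_k(t)\to u_f(t)\quad(t\ne0),\qquad u_k(\e_k/s)\to\ell(s)\quad(s\ne0)$$
locally uniformly. The images of the necks $\{\e_k/\sigma\le|t|\le\sigma\}$ shrink to $e(f)$ as $k\to\infty$ and then $\sigma\to0$.
\item For each sufficiently small $\e$, the polar discs of residue $\e$ form a compact set, and all of them have $\sup|g|<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give $\cO(-\sum\nu_jE_j)$ a metric that is induced by the $b_i$ near the exceptional set and is flat outside the $V_i$. Adding a small multiple of its curvature form to $\mu^*\omega$ gives a symplectic form on $\wt X$ taming $J$. The lifts of our curves meet the $E_j$ nonnegatively, so by \eqref{area} their areas are bounded. Polar discs converge near $\p D$ by Montel's theorem for $g$. We may therefore apply Gromov compactness \cite{MS} in $\wt X$ and project to $X$, which contracts the exceptional bubbles. By \eqref{area}, every nonconstant sphere in $X$ has positive intersection number with $H$. So the limit contains at most one such sphere.

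In (i) this sphere contains $q$ and a point outside $H$. It therefore crosses $H$ transversally at $q$, and the normalization of $w\circ\ell$ makes the parametrizations converge.

Now take polar discs with bounded residues. If there is no sphere in the limit, they converge uniformly, hence smoothly in the interior, and the residues stay away from $0$. If there is a sphere, the principal component misses $H$. The sphere is then not contained in $H$, and crosses it transversally at the limit of the points $t=0$. So it is a limit of maps $u_k(\sigma_k/s)$ with $\sigma_k\to0$. Transversality shows that $\sigma_k/\e_k$ tends to a nonzero limit. Hence $\e_k\to0$, and we may take $\sigma_k=\e_k$.

In this second case the principal component has area less than $\hbar$ by \eqref{area}, so it lies in $V$. Its projection by $\pi$ is holomorphic on $D$ and equals $x_0+f+g$ on $A$. This forces $g=0$, and the principal component is $u_f$. The convergence $g_k\to0$ is uniform on $\{|t|\ge\tau\}$, because the $u_k$ converge smoothly near $|t|=\tau$. This proves (ii), and (iii) follows.
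\end{proof}

\subsection{Transversality}

We use three moduli spaces:
\begin{itemize}
\item $\cP$ consists of the lines without passages;
\item $\cP_E$ consists of the pairs $(\ell,s)$, with $s>0$ real, such that $s$ is the only passage of the line $\ell$ and has type $E$;
\item $\cQ_\e$ consists of the pairs $(u,z)$, with $0<z\le z_0$, such that $u$ is a polar disc of residue $\e$ and $z$ is its only passage and has type $E$.
\end{itemize}
Let $\cP'$ be the set of lines not in $\cP$ that are, on a neighborhood of their passages, uniform limits of holomorphic maps without passages. Define $\cP_E'$ and $\cQ_\e'$ in the same way, using approximating maps with exactly one passage, which has type $E$ and tends to the marked point. The primed sets contain all the further limit points of the unprimed ones for which the marked point stays in the allowed range.

\begin{lemma}\label{transversality}
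For generic $J$ and all sufficiently small $\e\in\{1,\frac12,\frac13,\dots\}$, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $\cP$, $\cP_E$ and $\cQ_\e$ are transversally cut out oriented manifolds of dimensions $2n$, $2n-2a+1$ and $1$. The conditions $z=z_0$ and $|f|=\rho$ are transversal on $\cQ_\e$ and never hold together.
\item Each of $\cP'$, $\cP_E'$ and $\cQ'_\e$ is covered by countably many manifolds whose dimensions are smaller by at least two. In particular $\cQ_\e'$ is empty.
\item On all these manifolds of lines, the map $\ell\mapsto\ell(0)$ is transversal to the point $x_*$, and to the restriction of $e$ to each stratum of $\cC'\cap\{|f|=\rho\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take one of the curves in question. Remove from its domain small disjoint discs about the passages and about the point sent to $q$. For (iii), remove also a disc about $s=0$. Call the remaining connected surface $\Sigma$. The removed discs are mapped to regions where $J$ is fixed and integrable. We center one of them at the marked point, if there is one; the marked point then becomes a real parameter in the complex structure of $\Sigma$.

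By \S2.1, a nearby curve is the same as a $J$-holomorphic map on $\Sigma$ whose loop on each new boundary circle is $\Lambda x$, with $x$ in the corresponding set $\cD$. At a smooth point of $X$ we take $\pi$ to be a chart, so that $\cD$ is open in $\cH$.

If each $x$ is allowed to vary freely in $\cH$, this boundary problem is Fredholm. Indeed, its linearization is that of a Cauchy--Riemann problem on a sphere, obtained by putting the removed discs back with the trivial bundle $\CC^n$. For a polar disc one also adds $\{|t|\ge1\}$ as the domain of $g$, and treats $f$ as a parameter. Restricting the $x$ to submanifolds of finite codimension preserves the Fredholm property. This covers the strata in Lemma \ref{codim}, the conditions at $q$, and the conditions in (iii). By separability, countably many such problems suffice.

Lines contained in $U$ are projective lines and are regular. Every other curve has injective points in the open set where $J$ may be varied. To see this, restrict the curve to the preimage of $X\sm\bigcup V_i$. The restriction is proper, and the point over $q$ is an injective point. So injective points are dense in the component of that point \cite[\S\S2.4--2.5]{MS}, and this component leaves $U$.

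An element of the cokernel of the universal linearized operator vanishes near these injective points. It then vanishes on all of $\Sigma$ by unique continuation. Thus the universal operator is onto, whatever the submanifolds are. The Sard--Smale theorem, applied as in \cite[Chapter 3]{MS}, makes all the problems regular for generic $J$.

The unprimed spaces consist of ordinary curves in $\wt X$, so their dimensions follow from \eqref{chern}. The conditions at $q$ have real codimension $2n+2$. This gives
$$\dim\cP=2n+2(n+1)-(2n+2)=2n,\qquad \dim\cP_E=2n-2k_E-2+1,$$
where $k_E=a-1$. For $\cQ_\e$, compare with the disc $u_{f_*}$, which has index zero when $z$ is fixed. The intersection with $H$ adds $2(n+1)$, the conditions at $q$ subtract the same amount, and the parameter $z$ adds one.

For a curve in a primed set, the restriction to the disc about the marked passage, if any, lies in $\ov{\cD_E}$. The restrictions to the discs about the other passages lie in $\ov{\cD^\circ}$. With boundary conditions in $\cD_E$ and $\cD^\circ$ themselves, the index would be the one just computed. This is seen by splicing in the local approximations and using \eqref{chern}. But at least one restriction lies in a stratum of larger complex codimension, by Lemma \ref{codim}(ii). So the index drops by at least two.

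Finally, apart from the real conditions on $s$, $z$ and $|f|$, all the linearized operators are compact perturbations of complex linear ones. We give them the resulting complex orientations, and coorient the real conditions once and for all.
\end{proof}

\subsection{Two counts of lines}

Fix $J$ as in Lemma \ref{transversality}.

\begin{lemma}\label{counts}
\begin{enumerate}[label=(\roman*)]
\item There are finitely many $\ell\in\cP$ with $\ell(0)=x_*$, and their signed number is $\pm1$. There is no such line in $\cP'$.
\item There are finitely many $(f,\ell,s)\in\p\cC^\circ\times\cP_E$ with $\ell(0)=e(f)$. Their signed number is $\phi(\zeta)$, for a homomorphism $\phi:H_{2a-1}(X^\circ;\ZZ)\to\ZZ$. There are no other solutions of $\ell(0)=e(f)$ with $f\in\cC'$, $|f|=\rho$ and $(\ell,s)\in\cP_E\cup\cP_E'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\ell(0)$ stays in a compact subset of $X^\circ$. By Lemma \ref{compact}(i), the lines subconverge and their passages stay away from $0$ and $\infty$. Together with Lemma \ref{transversality}, this shows that $\ell\mapsto\ell(0)$ makes $\cP$ and $\cP_E$ into locally finite pseudocycles in $X^\circ$. Intersection with the second of these defines $\phi$; see \cite[\S6.5]{MS} and \cite{Zi}. The statements on finiteness, and the absence of other solutions, follow from the dimensions in (S1) and Lemma \ref{transversality}.

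The first pseudocycle has a degree, since $X^\circ$ is connected. We compute it at a point $x\in X^\circ$ close to a point of $H\sm\{q\}$. As $x$ tends to that point, lines with $\ell(0)=x$ subconverge to a sphere of area one through two points of $H$. Such a sphere lies in $H$. Hence, for $x$ close enough, all these lines lie in $U$. Exactly one projective line joins $x$ to $q$, and it is regular.
\end{proof}

\section{Gluing: Moving a passage from a disc to a line}

\begin{proof}[Proof of Theorem \ref{key}]
Let $\e$ be small and as in Lemma \ref{transversality}. The polar discs of residue $\e$ form a compact set and send $0$ to $q$. So the marked point $z$ is bounded away from $0$ on $\cQ_\e$. The set $\cQ_\e'$ is empty, and the bound $\sup|g|\le\eta$ is never attained. Therefore $\cQ_\e$ is a compact oriented one-manifold, and its boundary is the disjoint union of $\{z=z_0\}$ and $\{|f|=\rho\}$. We identify these two sets for small $\e$.

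Take boundary points $(u_k,z_k)$ with $\e_k\to0$, and let $(u_f,\ell)$ be a limit as in Lemma \ref{compact}(ii).

\medskip
\noindent{\it The end $z=z_0$.} The disc $u_f$ has a passage at $z_0$, and $\nu(u_f)\ge\nu(\gamma)$ by semicontinuity. By (S3) we have $f=f_*$, so $\ell(0)=x_*$. Near its passages, $\ell$ is a limit of maps without passages. Thus $\ell$ is one of the lines counted in Lemma \ref{counts}(i).

\medskip
\noindent{\it The end $|f|=\rho$.} By (S2), the disc $u_f$ has no passage in $\{|t|\le z_0\}$. In particular the node $e(f)$ is a smooth point. The passage $z_k$ can therefore stay neither on the disc nor in the neck. It cannot approach the point over $q$ either. So, along a subsequence, $s_k=\e_k/z_k$ tends to some $s\in(0,\infty)$, and $(\ell,s)\in\cP_E\cup\cP_E'$.

Near the passages of $u_f$, the maps $u_k$ have no passages. Hence $f\in\cC'$ by Lemma \ref{codim}(iii). Thus $(f,\ell,s)$ is one of the triples counted in Lemma \ref{counts}(ii).

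\medskip
At both ends no contact with the exceptional divisor is gained in the limit. So the lifts to $\wt X$ converge as well. The limit is a regular nodal curve of index zero, and its node lies in $V^*$, where $J$ is integrable. We now show that each of these finitely many nodal curves is the limit of exactly one boundary point of $\cQ_\e$.

Choose a holomorphic chart about the node, and $\sigma>0$ such that the chart contains the images of $\{|t|\le\sigma\}$ under $u_f$ and of $\{|s|\le\sigma\}$ under $\ell$. A holomorphic map from the annulus $\{st=\e,\ |s|\le\sigma,\ |t|\le\sigma\}$ to the chart has a unique expression
$$c+\alpha(t)+\beta(s),\qquad \alpha(0)=\beta(0)=0,$$
with $\alpha$ and $\beta$ holomorphic on the disc of radius $\sigma$. Its two boundary loops are
$$c+\alpha(t)+\beta(\e/t)\quad(|t|=\sigma),\qquad c+\alpha(\e/s)+\beta(s)\quad(|s|=\sigma).$$
They depend holomorphically on $(\e,c,\alpha,\beta)$, also at $\e=0$, where they bound two discs with a common center.

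Match these loops with $J$-holomorphic maps from $\{\sigma\le|t|\le1\}$ and $\{|s|\ge\sigma\}$ to $\wt X$. Impose the boundary condition on $\p D$, the conditions of a line at $s=\infty$, the passage condition, and the equation $z=z_0$ or $|f|=\rho$ of the end under consideration. This is a family of Fredholm equations on a fixed Banach manifold that depends smoothly on $\e$. At $\e=0$ it describes the nodal curve, and its linearization there is invertible.

The implicit function theorem gives exactly one nearby solution for each small $\e>0$. Under $t=\e/s$ this solution is a polar disc of residue $\e$, and it is a boundary point of $\cQ_\e$. At the second end its marked point is $z=\e/s$. Conversely, the convergence established above shows that every boundary point arises in this way when $\e$ is small.

The complex orientations vary continuously in this family. At the first end, the boundary sign is therefore the sign of $\ell$ in Lemma \ref{counts}(i), up to a factor that is the same for all points. At the second end, the real conditions are $\arg z=-\arg s=0$ and $|f|=\rho$. So the boundary sign is the intersection sign in Lemma \ref{counts}(ii), again up to a common factor.

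The signed number of boundary points of $\cQ_\e$ is zero. It follows that $\phi(\zeta)=\pm1$. Since $X^\circ$ retracts onto $C$, either $\phi$ or $-\phi$ is the required homomorphism.
\end{proof}

\section{Proof of Theorem \ref{structure} and completion of the proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{structure}]
Let $(V,p)$ be one of the singular points. Call an exceptional divisor over $p$ \emph{stable} if it is the type of a small stable disc. We first show that every stable divisor $E$ satisfies
\begin{equation}\label{range}
n/2<a(E)<n.
\end{equation}
Put $a=a(E)$. By Theorem \ref{key}, $\zeta$ is not a torsion class, and it is not a proper multiple of another class. Hence $\cC$ is nonempty and $1\le a\le n$. Lemma \ref{degreeone} excludes $a=n$.

The strict transform of $G$ gives a class in $H_{2a}(\wt V,L)$ with boundary $\zeta$. By the semipurity theorem for isolated singularities \cite[Chapter 6]{PS}, the map $H^k(\wt V,L;\QQ)\to H^k(\wt V;\QQ)$ is onto for $k\ge n$. By duality, the boundary map $H_{2a}(\wt V,L;\QQ)\to H_{2a-1}(L;\QQ)$ is zero for $2a\le n$. This proves \eqref{range}.

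Next we show, by induction on $\nu_i$, that for every $E_i$ there is a stable divisor $E$ with $a(E)\le a(E_i)$. Apply Lemma \ref{dichotomy} to a very small disc of type $E_i$. In the first case $E_i$ is itself stable. In the second case, each $j$ with $l_j>0$ has $\nu_j<\nu_i$. The induction hypothesis and \eqref{range} give $k_j\ge0$ for all such $j$. Thus any one of them satisfies $k_j<k_i$, and the stable divisor found for $E_j$ serves for $E_i$.

It follows that all $a(E_j)\ge2$, and that their minimum is attained by a stable divisor.

The germ $(V,p)$ is algebraic \cite{Ar}. By \eqref{canonical} it is numerically $\QQ$-Gorenstein with discrepancies $k_j$. A numerically $\QQ$-Gorenstein singularity with positive log discrepancies is $\QQ$-Gorenstein and log terminal \cite[Corollary 5.17]{BFFU}. Hence $p$ is rational and Cohen--Macaulay \cite{KM}. Since $H^1(\wt V,\cO)=0$, the exponential sequence and \eqref{canonical} give $K_{\wt V}\cong\cO(\sum k_jE_j)$. So $p$ is Gorenstein and terminal, and its minimal log discrepancy is $\min a(E_j)$.

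This proves {\bf(I)}. Applying \eqref{range} and Theorem \ref{key} to a stable divisor attaining the minimum proves {\bf(II)} and {\bf(III)}, since $H_{2a-1}(L)=H^{2(n-a)}(L)$. It remains to show that $n\ge5$. The case $n=2$ contradicts \eqref{range}.

Suppose $n=3$. Terminal Gorenstein threefold singularities are hypersurface singularities \cite{Re}. Gluing their Milnor fibers to $C$ gives a Liouville filling of the standard sphere, as in \cite[\S4]{FHYZ}. This filling contains a Lagrangian three-sphere, namely a vanishing cycle. But a Liouville filling of the standard sphere has vanishing symplectic cohomology, and therefore contains no closed exact Lagrangian submanifold \cite[\S\S5--6]{Se}. This is a contradiction.

Suppose $n=4$. Then $m=1$, and the minimal log discrepancy is $3$. The Weil divisor $G$ has a class of infinite order in $H^2(L)$, so it is not $\QQ$-Cartier. By the approximation theorems of Artin and Elkik \cite{Ar,El}, we may replace $(V,p)$ and the class of $G$ by algebraic ones.

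As $V$ is log terminal, the algebras $\bigoplus_{k\ge0}\cO_V(\pm kG)$ are finitely generated \cite{BCHM}. They define small projective modifications $V^\pm\to V$ that are isomorphisms over $V^*$. The strict transform of $\pm G$ on $V^\pm$ is relatively ample. Let $B^\pm$ be the fibers over $p$. We recall the proof of the inequality
\begin{equation}\label{flop}
\dim B^++\dim B^-\ge n-1
\end{equation}
from \cite[Lemma 5-1-17]{KMM}. Let $\Gamma$ be the normalized graph of $V^+\dashrightarrow V^-$. The sum of the pullbacks of the two ample divisors is relatively ample on $\Gamma$. If $\Gamma\to V$ contracted no divisor, this sum would be zero. Then $\Gamma\to V$ would be finite, and $G$ would be $\QQ$-Cartier. So $\Gamma$ has a divisor over $p$. That divisor is finite over $B^+\times B^-$, which proves \eqref{flop}.

For $n=4$, one of the $B^\pm$ thus contains a surface. The varieties $V^\pm$ are terminal, since they are small and crepant over $V$. So they are smooth in codimension two \cite[Corollary 5.18]{KM}. Blowing up the surface gives a divisor over $p$ with log discrepancy $2$. This is again a contradiction.
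\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $W$ has singular points $p_1,\dots,p_\ell$ with $\ell\ge1$. The proof of \cite[Theorem 1.7]{FHYZ} constructs a strongly plurisubharmonic defining function that has its minima at the $p_i$ and is Morse elsewhere. The construction uses only that the singularities are isolated. Removing small sublevel sets leaves a connected Liouville cobordism $C$ from the links to $\p W$, all of whose critical points have index at most $n$.

Viewed from its other end, $C$ is obtained from $S^{2n-1}$ by attaching cells of dimension at least $n$. Hence
\begin{equation}\label{connected}
H^k(C;\ZZ)=0\qquad\hbox{for }0<k<n.
\end{equation}
In particular $c_1(C)=0$, and Theorem \ref{structure} applies. It gives $n\ge5$ and $H^{2m}(L_1;\QQ)\ne0$ for some $m$ with $0<2m<n$. This contradicts both {\bf(A)} and {\bf(C)}.

By \eqref{connected} and excision, there is an injection
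$$H^{2m}\Big(\bigsqcup L_i;\QQ\Big)\longrightarrow H^{2m+1}\Big(C,\bigsqcup L_i;\QQ\Big)\cong H^{2m+1}(W;\QQ).$$
Since $3\le2m+1\le n$, this contradicts {\bf(B)}.

So $W$ is smooth. It is diffeomorphic to the ball by the theorem of Eliashberg--Floer--McDuff \cite[Theorem 1.5]{McD}.
\end{proof}

\begin{remark}
Landi's theorem \cite{La} implies that the minimal log discrepancy of a log terminal variety at the generic point of a subvariety is at most the codimension of that subvariety. With this result, \eqref{flop} excludes $m=1$ for every $n\ge4$. The value $k=3$ can then be omitted from {\bf(B)}, and $k=2$ from {\bf(C)}. We have not used this above.
\end{remark}

\end{document}
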